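\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nc}{\mathcal{N}^{c}}
\newcommand{\Ne}{\mathcal{N}^{e}}
\newcommand{\Hl}{\mathcal{H}_{\ell}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Critical Points of Deterministic Eigenfunctions]{On Critical Points and the Trispectrum for Deterministic Eigenfunctions and Hecke Spherical Harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
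We prove that every normalized spherical harmonic of degree $\ell$ whose trispectrum is at most $K$ has at least $c(K)\ell^2$ local extrema. This is the order given by the Kac--Rice formula for random harmonics, and the largest possible one. The corresponding lower bound holds on every closed surface of positive or of negative curvature. The proof combines the conservation of the stress tensor with compensated compactness. We also bound the trispectrum of the Hecke eigenfunctions on the sphere, without logarithmic loss. It follows unconditionally that, in each degree, all but an arbitrarily small proportion of them have a number of critical points of exact order $\ell^2$.
\end{abstract}

\maketitle

\begin{itemize}
\item \textbf{AMS Classification}: 58J50, 35P20, 33C55, 11F27, 60G60.

\item \textbf{Keywords and Phrases}: Critical Points, Trispectrum, Spherical Harmonics, Hecke Eigenfunctions, Stress Tensor, Random Wave Model
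\end{itemize}

\section{Introduction and Main Results}

\subsection{Critical points and the trispectrum}

Let $M$ be a closed connected smooth Riemannian surface. By an \emph{eigenfunction} on $M$ we mean a real solution of
\begin{equation*}
\Delta f+\lambda f=0,\qquad \lambda>0,\qquad \frac{1}{\mathrm{Area}(M)}\int_M f^2\,dx=1 .
\end{equation*}
Its \emph{trispectrum} is the integral of the fourth Hermite polynomial $H_4(u)=u^4-6u^2+3$,
\begin{equation*}
h_4(f):=\int_M H_4(f(x))\,dx=\int_M f^4\,dx-3\,\mathrm{Area}(M).
\end{equation*}
On the sphere $\Sp$ we have $\lambda=\lambda_\ell=\ell(\ell+1)$, and the eigenspace $\Hl$ consists of the spherical harmonics of degree $\ell$.

An eigenfunction may have curves of critical points. We therefore write $\Nc(f)$ for the number of connected components of $\{\nabla f=0\}$, and $\Ne(f)$ for the number of components which contain a local extremum. The number of the latter which lie in a set $U$ is $\Ne(f;U)$. For Morse functions these are the usual numbers of critical points and of local extrema. After stereographic projection, the critical set of a spherical harmonic is defined by polynomials of degree $O(\ell)$ in two variables, so the Milnor--Thom bound gives
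\begin{equation}\label{bezout}
\Ne(f)\le \Nc(f)\le C\ell^2,\qquad f\in\Hl .
\end{equation}

For a Gaussian spherical harmonic $f_\ell$ of unit variance, the Kac--Rice formula gives $\E[\Nc(f_\ell)]\sim\frac{2}{\sqrt3}\lambda_\ell$, see \cite{CMW}. Cammarota and Marinucci \cite{CM} discovered that the fluctuations are governed by the trispectrum:
\begin{equation}\label{CM}
\Nc(f_\ell)-\E[\Nc(f_\ell)]=-\frac{\lambda_\ell}{72\sqrt3\,\pi}\int_{\Sp}H_4(f_\ell(x))\,dx+o_p\big(\ell\sqrt{\log\ell}\big).
\end{equation}
In the Gaussian ensemble, then, a deficit of critical points goes with an excess of trispectrum. Following Berry \cite{Berry}, this ensemble is studied as a model for individual eigenfunctions. Our aim is to show that a relation of the same kind holds for every eigenfunction, with no randomness, and to apply it to the arithmetic eigenfunctions of the sphere.

\subsection{Main results}

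Our first result says that a bounded trispectrum forces the Kac--Rice order of magnitude.

\begin{theorem}\label{main}
Assume that the Gauss curvature of $M$ vanishes nowhere, and let $K>0$. There is $c=c(M,K)>0$ such that every eigenfunction with $h_4(f)\le K$ satisfies
\begin{equation*}
\Ne(f)\ge c\,\lambda .
\end{equation*}
If the curvature is negative, then for every non-empty open set $U$ we also have $\Ne(f;U)\ge c\lambda$ for $\lambda\ge\lambda_0$, where now $c$ and $\lambda_0$ depend on $M$, $K$ and $U$.
\end{theorem}

In particular, along any sequence of spherical harmonics with $o(\ell^2)$ critical points the trispectrum tends to $+\infty$.

\begin{remark}
On the sphere the conclusion has the optimal order, by \eqref{bezout}. Neither hypothesis can be dropped:
\begin{enumerate}[i)]
\item the zonal harmonic $\sqrt{2\ell+1}\,P_\ell(\cos\theta)$ has $\Nc=\ell+1$, although its trispectrum is only $O(\log\ell)$;
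\item on the flat torus, $\sqrt2\cos(nx_1)$ has bounded trispectrum and $\Nc=2\sqrt\lambda$.
\end{enumerate}
\end{remark}

We turn to the arithmetic application. Identify $\Sp$ with the pure quaternions of norm one, and let a non-zero quaternion $\alpha$ act on $\Hl$ by $\rho(\alpha)f(x)=f(\alpha^{-1}x\alpha)$. Let $\mathcal O(n)$ be the set of Hurwitz quaternions of norm $|\alpha|^2=n$. The Hecke operators
\begin{equation*}
T_n=\frac1{24}\sum_{\alpha\in\mathcal O(n)}\rho(\alpha),\qquad n=1,2,\dots
\end{equation*}
are self-adjoint and commute. The operator $T_1$ is the projection onto the harmonics invariant under the $24$ units, a space of dimension $d_\ell=\ell/6+O(1)$. The \emph{Hecke harmonics} $f_1,\dots,f_{d_\ell}$ of degree $\ell$ are the normalized joint eigenfunctions in this space. They are unique up to sign, and they are expected to behave like random harmonics \cite{BSS,Magee}. In Section \ref{hecke} we prove the following bound.

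\begin{proposition}\label{L4}
There is an absolute constant $C$ such that, for all $\ell\ge1$,
\begin{equation*}
\sum_{j=1}^{d_\ell}\Big(\int_{\Sp}f_j^4\,dx\Big)^{1/2}\le C\,d_\ell .
\end{equation*}
\end{proposition}

Together with Theorem \ref{main}, it yields our second main result.

\begin{theorem}\label{mainhecke}
For every $\varepsilon>0$ there is $c>0$ such that, for every $\ell\ge 1$, all but at most $\varepsilon d_\ell$ of the Hecke harmonics of degree $\ell$ satisfy
\begin{equation*}
c\,\ell^2\le\Ne(f_j)\le\Nc(f_j)\le C\ell^2 .
\end{equation*}
In particular, the mean number of critical points over the Hecke basis has exact order $\ell^2$.
\end{theorem}

\begin{proof}
By Proposition \ref{L4} and Markov's inequality, at most $CK^{-1/2}d_\ell$ indices have $h_4(f_j)>K$. Take $K=(C/\varepsilon)^2$, and apply Theorem \ref{main} and \eqref{bezout} to the other indices.
\end{proof}

\begin{remark}
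Our results concern the order of magnitude only. We do not prove that $\Nc(f_j)\sim\frac2{\sqrt3}\ell^2$, as the Gaussian model predicts. The constant $c(M,K)$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Discussion: individual eigenfunctions and the random wave model}

Yau \cite{Yau} asked whether the number of critical points of eigenfunctions must grow with the eigenvalue. Jakobson and Nadirashvili \cite{JN} found a torus on which it stays bounded along a subsequence, and Buhovsky, Logunov and Sodin \cite{BLS} found one on which eigenfunctions have infinitely many isolated critical points. For recent progress on Yau's question on closed surfaces, see Gu and Yau \cite{GY}. Lower bounds of the full order $\lambda$ have been obtained by separation of variables, or by proving convergence to a Gaussian field, as in Bourgain's derandomization on the torus \cite{Bourgain}. Theorem \ref{main} replaces Gaussianity by an upper bound for a single moment.

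For Hecke harmonics, B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS} conjectured equidistribution and Gaussian moments. Quantum ergodicity for averaging operators on the sphere was proved by Brooks, Le Masson and Lindenstrauss \cite{BLL}. Equidistribution in shrinking sets is studied by Sanchez Garza \cite{SG}, and lower bounds for the number of nodal domains by Magee \cite{Magee}. We know of no earlier lower bound of order $\ell^2$ for their critical points.

The core of Theorem \ref{main} is a local statement, Proposition \ref{local}, which needs no assumption on the curvature. It shows that on any surface a sequence of eigenfunctions which equidistributes in phase space and is bounded in $L^4(U)$ satisfies $\liminf\Ne(f;U)/\lambda>0$. It can therefore be combined with fourth moment bounds for Maass forms, for which we refer to \cite{HK,RW}.

Several of our tools are borrowed. Local weak limits of eigenfunctions are those of \cite{Bourgain,ABL,Ing}. The stress tensor and its potential are classical, and the auxiliary function in Lemma \ref{ridge} is in the spirit of Ekeland's variational principle. The idea of bounding fourth moments by the Petersson norm of a theta series is taken from Steiner \cite{Steiner} and Khayutin, Nelson and Steiner \cite{KNS}.

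The main new observation is the following. If a wave has no local maxima, one can climb indefinitely from a nearly highest point, and so the wave has a long and almost level ridge. Conservation of the stress tensor determines the height of this ridge in terms of the mean stress. Only a single plane wave is consistent with this value.

\subsection{Plan of the paper}

Section \ref{stress} classifies the stationary planar waves without extrema. Section \ref{proofmain} transfers this classification to eigenfunctions and proves Theorem \ref{main}. Section \ref{hecke} proves Proposition \ref{L4}, using two estimates which are postponed to Appendix \ref{appendix}. Throughout, $A\lesssim B$ means $A\le CB$, and $B_r=B(0,r)$ is a Euclidean disc.

\section{The Stress Tensor and Waves without Peaks}\label{stress}

A \emph{wave} is a real solution of $\Delta u+u=0$ on $\R^2$; waves are real analytic. A \emph{peak} of a continuous function $u$ is a relatively compact open set $V$ with non-empty boundary such that
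\begin{equation*}
\max_{\overline V}u>\max_{\partial V}u\qquad\text{or}\qquad\min_{\overline V}u<\min_{\partial V}u .
\end{equation*}
Peaks persist under uniformly small perturbations of $u$. To a wave we attach the cofactor matrix of its stress tensor,
\begin{equation}\label{W}
W[u]=\tfrac12\big(u^2+|\nabla u|^2\big)I-\nabla u\otimes\nabla u,\qquad \det W[u]=\tfrac14\big(u^4-|\nabla u|^4\big).
\end{equation}
We have $\partial_2W_{11}-\partial_1W_{12}=(\Delta u+u)\,\partial_2u=0$, and similarly for the second row. Hence there is a map $S:\R^2\to\R^2$ with $DS=W[u]$.

\begin{lemma}\label{ridge}
Let $u$ be a wave without peaks, $r\ge1$ and $0<\eta<1$. Assume that $|u|\le A$ on $B(x_0,r+1)$ and $|u(x_0)|\ge(1-\eta)A>0$. Then there is $x_1$ with $|x_1-x_0|=r$ and
\begin{equation*}
\big|S(x_1)-S(x_0)-\tfrac12A^2(x_1-x_0)\big|\le C\eta A^2r,
\end{equation*}
where $C$ is an absolute constant.
\end{lemma}

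\begin{proof}
We may assume $x_0=0$ and $u(0)>0$. Interior estimates give $|\nabla u|\lesssim A$ on $\overline{B_r}$. Put $F(y)=S(y)-S(0)-\frac12u(y)^2y$. Then
\begin{equation*}
DF=\tfrac12|\nabla u|^2I-\nabla u\otimes\nabla u-u\,y\otimes\nabla u,
\end{equation*}
so that
\begin{equation}\label{dom}
\|DF\|\le L\,|\nabla u|\quad\text{on }\overline{B_r},\qquad L=CAr .
\end{equation}
Let $Z$ be the set where $G=2Lu-|F|$ attains its maximum over $\overline{B_r}$. For $z\in Z$, the inequality $G(z)\ge G(0)$ gives
\begin{equation*}
|F(z)|\le2L\big(u(z)-u(0)\big)\le2L\eta A,\qquad (1-\eta)A\le u(z)\le A .
\end{equation*}
Thus any point of $Z\cap\partial B_r$ can serve as $x_1$. Suppose that $Z\subset B_r$, and let $z\in Z$.

First, $\nabla u(z)=0$: otherwise, by \eqref{dom}, $G$ would increase in the direction of $\nabla u(z)$. The Hessian of $u$ at $z$ has trace $-u(z)<0$. Choose orthonormal coordinates $(s,t)$ centred at $z$ which diagonalize it, with $\partial_s^2u(z)<0$. Near $z$, the equation $\partial_su=0$ defines an analytic curve $\gamma(t)=(s(t),t)$ with $s'(0)=0$, so that $|\gamma'|<2$. For fixed $t$, the function $u(\cdot,t)$ has a strict maximum on this curve. Put $\psi=u\circ\gamma$; then $|\nabla u|=|\psi'|$ along $\gamma$.

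Suppose that $\psi$ is not constant. Being analytic, it is strictly monotone on each side of $0$. If it decreases away from $0$ on both sides, then $z$ is a strict local maximum and $u$ has a peak. If it increases away from $0$ on one side, then for small $t$ on that side \eqref{dom} gives
\begin{equation*}
|F(\gamma(t))-F(z)|<2L\big(\psi(t)-\psi(0)\big),
\end{equation*}
whence $G(\gamma(t))>G(z)$. Both cases are impossible, so $\psi$ is constant.

It follows that near $z$ the critical set of $u$ is the arc $\gamma$, that $u$ and $F$ are constant on this arc, and that $u$ is strictly smaller off it. In particular $Z$ coincides with $\gamma$ near $z$. Hence $Z$ is a compact one-dimensional manifold, and a thin tubular neighbourhood of one of its components is a peak. This contradiction proves the lemma.
\end{proof}

\begin{proposition}\label{plane}
Let $u$ be a random wave with translation-invariant law and $\E[u(0)^2]<\infty$. If $u$ almost surely has no peaks, then almost surely $u(y)=A\cos(k\cdot y+\theta)$ for some $A\ge0$, $|k|=1$ and $\theta\in\R$.
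\end{proposition}

\begin{proof}
By interior estimates $\E|\nabla u(0)|^2<\infty$. Let $\mathcal I$ be the $\sigma$-algebra of translation-invariant events, and set
\begin{equation*}
\Sigma=\E[\nabla u(0)\otimes\nabla u(0)\mid\mathcal I].
\end{equation*}
By the ergodic theorem, almost surely $\int_{B_R}(u^2+|\nabla u|^2)=O(R^2)$, and the rescaled fields $(\nabla u\otimes\nabla u)(R\,\cdot)$ and $u^2(R\,\cdot)$ converge as distributions to $\Sigma$ and $\E[u(0)^2\mid\mathcal I]$. Rescaling the identity $\Delta(u^2)=2(|\nabla u|^2-u^2)$, we find that $\E[u(0)^2\mid\mathcal I]=\tr\Sigma$. Therefore
\begin{equation}\label{mean}
DS(R\,\cdot)\longrightarrow(\tr\Sigma)I-\Sigma\qquad\text{as }R\to\infty .
\end{equation}
We fix a realization which has these properties and no peaks.

\emph{Step 1: $u$ is bounded.} Suppose not. Let $x_R$ maximize $|u(x)|(R-|x|)$ over $\overline{B_R}$, put $d=R-|x_R|$, and write the maximum as $Rm_R$. Then $m_R\to\infty$. Interior estimates give $|u|=O(R)$ on $B_R$, so $d\to\infty$ as well. Fix a small $\eta>0$, and put
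\begin{equation*}
r=\eta d/4,\qquad A=|u(x_R)|/(1-\eta).
\end{equation*}
By maximality, $|u|\le A$ on $B(x_R,4r)$. Lemma \ref{ridge} provides $x_1$ at distance $r$ from $x_R$ with $|S(x_1)-S(x_R)|\ge A^2r/4$. Since $S$ is $CA^2$-Lipschitz on $B(x_R,3r)$, we have
\begin{equation*}
|S(x_1+z)-S(x_R+z)|\ge A^2r/8\qquad\text{for }|z|\le cr .
\end{equation*}
Integrating $DS$ along the corresponding parallel segments, we obtain
\begin{equation*}
\int_{B_R}\|DS\|\gtrsim A^2r^2\gtrsim\eta^2m_R^2R^2 .
\end{equation*}
The left-hand side is $O(R^2)$, a contradiction.

\emph{Step 2: $\Sigma$ is singular.} Let $A=\sup|u|$; we may assume $A>0$. Now $S$ is globally Lipschitz, so \eqref{mean} implies, for every fixed $x_0$,
\begin{equation*}
\frac{S(x_0+Ry)-S(x_0)}{R}\longrightarrow\big((\tr\Sigma)I-\Sigma\big)y\qquad\text{locally uniformly in }y .
\end{equation*}
Choose $x_0$ with $|u(x_0)|\ge(1-\eta)A$. In Lemma \ref{ridge}, let $r\to\infty$ and then $\eta\to0$. This shows that $A^2/2$ is an eigenvalue of $(\tr\Sigma)I-\Sigma$, and hence of $\Sigma$.

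The Fourier transform of $u$ is supported on the unit circle. The restriction of $u$ to any line is thus a real entire function $g$ of exponential type at most one, bounded by $A$ on the real axis. Such functions satisfy $g^2+(g')^2\le A^2$, see \cite{DS}. Hence $u^2+|\nabla u|^2\le A^2$, and averaging gives $\tr\Sigma\le A^2/2$. Since $\Sigma$ is positive semi-definite, its other eigenvalue is zero.

Finally, choose an $\mathcal I$-measurable unit vector $w$ in the kernel of $\Sigma$. Then $\E[(\partial_wu(y))^2]=0$ for every $y$. So almost surely $u$ depends on one variable only, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first show that eigenfunctions with few extrema oscillate in only one direction at almost every point. We then show that this is incompatible with non-zero curvature.

\subsection{Eigenfunctions with few extrema}

We use the decomposition lemma of Fonseca, M\"uller and Pedregal \cite[Lemma 1.2]{FMP}. Let $Q$ be a disc and let $w_j$ be bounded in $H^1(Q;\R^2)$. Then, along a subsequence, there are $\tilde w_j\in H^1(Q;\R^2)$ such that $|\nabla\tilde w_j|^2$ is uniformly integrable and the measure of $\{\nabla\tilde w_j\ne\nabla w_j\}$ tends to zero.

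\begin{proposition}\label{local}
Let $U$ be an open subset of a Riemannian surface. Let $f_j$ be real solutions of $\Delta f_j+\lambda_jf_j=0$ on $U$, bounded in $L^4(U)$, with $\lambda_j\to\infty$ and $\Ne(f_j;U)=o(\lambda_j)$. Then the tensors $\lambda_j^{-1}df_j\otimes df_j$ are bounded in $L^2_{\rm loc}(U)$, and each of their weak limits $\Sigma$ has rank at most one almost everywhere.
\end{proposition}

\begin{proof}
We work in isothermal coordinates, with metric $\varrho^2|dx|^2$, on a coordinate disc $Q$ which is compactly contained in the chart and in $U$. Derivatives are Euclidean, and $\Sigma$ is written in the orthonormal frame. We pass to subsequences without comment.

\emph{Step 1: the local limit.} Put $\epsilon_j=\lambda_j^{-1/2}$, choose $x$ uniformly in $Q$, and define
\begin{equation*}
u_{j,x}(y)=f_j\big(x+\epsilon_jy/\varrho(x)\big).
\end{equation*}
This function solves $\Delta u+q_{j,x}u=0$, where $q_{j,x}\to1$ smoothly on compact sets, uniformly in $x$. For fixed $y$, the map $x\mapsto x'=x+\epsilon_jy/\varrho(x)$ tends to the identity in $C^1$. Hence interior estimates give
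\begin{equation}\label{tight}
\E\|u_{j,x}\|^4_{C^2(B_R)}\le C_R\,\E\int_{B_{R+1}}u_{j,x}^4\le C_R' .
\end{equation}
This proves the asserted $L^2$ bound. It also shows that $u_{j,x}$ converges in law, in $C^1_{\rm loc}$, to a random wave $u$ with $\E[u(0)^4+|\nabla u(0)|^4]<\infty$. The law of $u$ is translation-invariant. Indeed, $u_{j,x}(y+\cdot)$ equals $u_{j,x'}$ up to a dilation which tends to the identity, and the law of $x'$ tends to that of $x$ in total variation.

\emph{Step 2: $u$ has no peaks.} The functions which have a peak compactly contained in $B_R$ form an open set. Suppose that $u$ belongs to it with positive probability. Then, for a set of $x$ whose measure is bounded below, $f_j$ has a peak inside the disc $B(x,CR\epsilon_j)$. A maximal disjoint family of these discs has at least $c\lambda_j$ members. Each peak $V$ contains a local extremum at which $f_j$ takes a value that it does not take on $\partial V$. By Sard's theorem $f_j$ is constant on each component of its critical set, so the component of this extremum lies in $V$. Thus $\Ne(f_j;U)\ge c\lambda_j$, contrary to our assumption.

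By Proposition \ref{plane}, $u=A\cos(k\cdot y+\theta)$. By \eqref{W}, $\det W[u]=\frac14A^4\cos(2k\cdot y+2\theta)$. This has spatial mean zero, and $\det W[u](0)$ is integrable. The ergodic theorem gives
\begin{equation}\label{zero}
\E\big[\det W[u](0)\big]=0 .
\end{equation}

\emph{Step 3: compensated compactness.} Consider the matrix fields
\begin{equation*}
X_j(x)=\varrho(x)^2\,W[u_{j,x}](0)=\tfrac12\big(\varrho^2f_j^2+\epsilon_j^2|\nabla f_j|^2\big)I-\epsilon_j^2\,\nabla f_j\otimes\nabla f_j .
\end{equation*}
They are bounded in $L^2(Q)$ by \eqref{tight}. Since $\epsilon_j^2|\nabla f_j|^2-\varrho^2f_j^2=\frac12\epsilon_j^2\Delta(f_j^2)$ tends to zero weakly, their weak limit is $X=\varrho^2((\tr\Sigma)I-\Sigma)$. Note that $\det X=\varrho^4\det\Sigma$.

As in the computation after \eqref{W}, the curls of the two rows of $X_j$ are, up to sign, $\frac12f_j^2\partial_2(\varrho^2)$ and $\frac12f_j^2\partial_1(\varrho^2)$. These are bounded in $L^2(Q)$. Solving a Poisson equation, we can write
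\begin{equation*}
X_j=\nabla w_j+R_j,
\end{equation*}
with $w_j$ and $R_j$ bounded in $H^1(Q)$. We may assume that $R_j$ converges strongly in $L^2(Q)$. Put $\tilde X_j=\nabla\tilde w_j+R_j$, with $\tilde w_j$ given by the decomposition lemma. Then $|\tilde X_j|^2$ is uniformly integrable, and $\tilde X_j=X_j$ outside a set whose measure tends to zero. In particular $\tilde X_j\to X$ weakly in $L^2(Q)$.

The Jacobian is weakly continuous on $H^1$ in the sense of distributions, so $\det\tilde X_j\to\det X$ in that sense. By uniform integrability the convergence also holds weakly in $L^1(Q)$. On the other hand, the random matrices $\varrho(x)^{-2}\tilde X_j(x)$ converge in law to $W[u](0)$, and their determinants are uniformly integrable. By \eqref{zero},
\begin{equation*}
\frac1{|Q|}\int_Q\det\Sigma=\lim_{j\to\infty}\frac1{|Q|}\int_Q\varrho^{-4}\det\tilde X_j=\E\big[\det W[u](0)\big]=0 .
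\end{equation*}
Since $\Sigma$ is positive semi-definite, $\det\Sigma=0$ almost everywhere in $Q$.
\end{proof}

\subsection{Crossing geodesics}

Suppose that Theorem \ref{main} fails, and take $U=M$ for its first assertion. Then there are eigenfunctions $f_j$, bounded in $L^4(M)$, with $\lambda_j\to\infty$ and $\Ne(f_j;U)=o(\lambda_j)$. For the first assertion, $\lambda_j\to\infty$ follows from $\Ne(f_j)\ge1$.

Along a subsequence, $f_j$ has a semiclassical measure $\mu$, see \cite[Chapter 5]{Zworski}. This is a non-zero finite measure on the unit tangent bundle $SM$, invariant under the geodesic flow $g_t$, such that the weak limit $\Sigma$ of $\lambda_j^{-1}df_j\otimes df_j$ is the push-forward to $M$ of $v\otimes v\,d\mu(v)$. The projection of $\mu$ to $M$ is the weak limit of $f_j^2\,dx$, and has density $\tr\Sigma\in L^2(M)$. By Proposition \ref{local}, for almost every $x\in U$ with $\tr\Sigma(x)>0$, the conditional measure of $\mu$ above $x$ is carried by two opposite vectors $\pm v(x)$.

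\begin{lemma}\label{cross}
The support of $\mu$ does not contain two linearly independent vectors based at the same point of $U$.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ be such vectors, based at $x_0$. Let $D\subset U$ be a geodesic disc about $x_0$ of small radius $\tau$. For $i=1,2$, choose a small transversal $\Gamma_i$ to the flow through $v_i$. By invariance, the restriction of $\mu$ to the flow box $\{g_t\xi:\xi\in\Gamma_i,\ |t|<2\tau\}$ has the form $\nu_i\otimes dt$, and $m_i=\nu_i(\Gamma_i)>0$. If the transversals are small enough, the flow boxes project to two thin tubes which traverse $D$ and meet only near $x_0$. Each of their geodesic segments cuts $D$ in two. For $x\in D$ define
\begin{equation*}
a_i(x)=\nu_i\{\xi\in\Gamma_i:\ x\text{ lies to the left of the segment through }\xi\}.
\end{equation*}
The distributional gradient of $a_i$ is the push-forward of $v\,d\mu(v)$ from the $i$-th flow box, rotated by a right angle. Hence $|\nabla a_i|\le\tr\Sigma$, so $a_i\in H^1(D)$. Moreover $\nabla a_i(x)$ is almost everywhere zero or orthogonal to $v(x)$. It follows that $da_1\wedge da_2=0$ almost everywhere.

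However, $a_i$ equals $0$ on one side of the $i$-th tube and $m_i$ on the other. Mollify $a_1$ and $a_2$, and apply Stokes' theorem on a circle close to $\partial D$. On this circle $da_2$ is supported in two arcs, over which its integrals are $m_2$ and $-m_2$. The function $a_1$ equals $0$ on one of these arcs and $m_1$ on the other. The mollifications converge in $H^1_{\rm loc}$, so
\begin{equation*}
\int_D da_1\wedge da_2=\pm m_1m_2\ne0,
\end{equation*}
a contradiction.
\end{proof}

If the curvature is negative, a theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN} states that every semiclassical measure has full support in $SM$. This contradicts Lemma \ref{cross}.

Now let the curvature $\kappa$ be positive, so that $U=M$. Suppose that every point of $\supp\mu$ had a neighbourhood meeting $\supp\mu$ in a single orbit segment. By compactness, the projection of $\mu$ would then be carried by finitely many curves, whereas it has a density. Hence there are $v\in\supp\mu$ and vectors $v_n\in\supp\mu\setminus\{v\}$, in a fixed transversal through $v$, such that $v_n\to v$.

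Use Fermi coordinates along the geodesic of $v$. On any fixed time interval and for large $n$, the geodesic of $v_n$ is the graph of a function $y_n\not\equiv0$. Along a subsequence,
\begin{equation*}
\frac{y_n}{|y_n(0)|+|y_n'(0)|}\longrightarrow J
\end{equation*}
locally uniformly, where $J$ is a non-zero solution of the Jacobi equation $J''+\kappa J=0$. Since $\min\kappa>0$, the function $J$ has a zero, and this zero is simple. Hence $y_n$ has a zero for large $n$. At that point the two geodesics meet, and they do so transversally because $y_n\not\equiv0$. Since $\supp\mu$ is invariant, this again contradicts Lemma \ref{cross}. Theorem \ref{main} is proved. \qed

\section{The Trispectrum of Hecke Harmonics}\label{hecke}

In this section we prove Proposition \ref{L4}. We use the uniform probability measure $\sigma$ on $\Sp$, and write $E_j$ for the orthogonal projection of $\Hl$ onto $f_j$. Define $a_j(n)$ by $T_nf_j=\sqrt n\,a_j(n)f_j$. Since $T_n=T_1T_nT_1$, we have
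\begin{equation}\label{spectral}
n^{-1/2}\,T_n=\sum_ja_j(n)E_j\qquad\text{on }\Hl .
\end{equation}
We shall bound the fourth moment of $f_j$ by a Hilbert norm of $E_j$. Modularity then allows us to invert \eqref{spectral}, and it remains to estimate the same norm of $T_n$.

\subsection{A norm which controls the fourth moment}

Under conjugation by rotations, $\mathrm{End}(\Hl)$ splits into one copy of each of $\mathcal H_0,\dots,\mathcal H_{2\ell}$. Let $\Pi_m$ be the corresponding projections, which are orthogonal for the Hilbert--Schmidt product.

For $L\ge1$, choose a zonal probability density $b_L$, supported in a cap of radius $1/(2L)$, whose derivatives of order $i\le2$ are $O(L^{2+i})$. Put $k_L=b_L*b_L$. This kernel obeys the same derivative bounds and is supported in a cap of radius $1/L$. It acts on $\mathcal H_m$ by the multiplier $\hat k_L(m)=\hat b_L(m)^2\ge0$. Since $P_m(\cos\theta)$ is a convex combination of the functions $\cos i\theta$ with $0\le i\le m$, we have $\hat k_L(m)\ge1/2$ for $m\le L$. Define
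\begin{equation*}
\langle A,B\rangle_*=\sum_{L\le2\ell}\frac1L\sum_{m=0}^{2\ell}\hat k_L(m)\,\langle\Pi_mA,\Pi_mB\rangle,
\end{equation*}
where, here and below, $L$ runs over $1,2,4,\dots$. Then
\begin{equation}\label{star}
\|A\|_*^2\gtrsim\sum_{m\le\ell}\frac{\|\Pi_mA\|^2}{m+1}.
\end{equation}

\begin{lemma}\label{symbol}
We have $\int f_j^4\,d\sigma\lesssim\ell\,\|E_j\|_*^2$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the zonal probability density proportional to $\big(\sum_{m\le\ell/2}(2m+1)P_m\big)^2$. It has degree at most $\ell$, and $\Phi\gtrsim\ell^2$ on the cap of radius $1/\ell$. Interior estimates give $f_j(x)^2\lesssim\ell^2\int_{B(x,1/\ell)}f_j^2\,d\sigma$, and so $f_j^2\lesssim\Phi*f_j^2$. The multipliers of $\Phi$ have modulus at most one. Writing $(f_j^2)_m$ for the component of $f_j^2$ in $\mathcal H_m$, we obtain
\begin{equation*}
\int f_j^4\,d\sigma\lesssim\sum_{m\le\ell}\|(f_j^2)_m\|^2 .
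\end{equation*}

Let $\mathcal D$ be the map which sends an operator on $\Hl$ to the restriction of its integral kernel to the diagonal. Then $\mathcal DE_j=f_j^2$, the map $\mathcal D$ commutes with rotations, and $\mathcal D\mathcal D^*$ has kernel $(2\ell+1)^2P_\ell(x\cdot y)^2$. By Schur's lemma,
\begin{equation*}
\|(f_j^2)_m\|^2=(2\ell+1)^2\gamma_m\|\Pi_mE_j\|^2,\qquad\gamma_m=\frac12\int_{-1}^1P_\ell(t)^2P_m(t)\,dt .
\end{equation*}
For odd $m$ we have $\gamma_m=0$. For even $m$, the classical formula for a triple product of Legendre polynomials reads
\begin{equation*}
\gamma_m=\frac{c_{m/2}^2\,c_{\ell-m/2}}{(2\ell+m+1)\,c_{\ell+m/2}},\qquad c_r=4^{-r}\binom{2r}{r}\asymp(r+1)^{-1/2}.
\end{equation*}
Thus $\gamma_m\lesssim1/(\ell(m+1))$ for $m\le\ell$, and \eqref{star} concludes the proof.
\end{proof}

\subsection{Modular forms}

Put $k=2\ell+2$. By the Eichler correspondence (see \cite{Eichler,BSS}), the series
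\begin{equation*}
F_j(z)=\sum_{n\ge1}a_j(n)\,n^{(k-1)/2}e^{2\pi inz},\qquad j=1,\dots,d_\ell,
\end{equation*}
are the distinct normalized newforms of weight $k$ for $\Gamma_0(2)$. We use the following standard facts \cite[Chapter 14]{IK}.
\begin{enumerate}[i)]
\item The $F_j$ are orthogonal for the Petersson norm $\|F\|^2=\int_{\Gamma_0(2)\backslash\mathbb H}|F|^2y^{k-2}\,dx\,dy$.
\item We have $a_j(2)=\pm2^{-1/2}$ and $a_j(2n)=a_j(2)a_j(n)$. The form $F_j$ is an eigenvector of the Fricke involution, with an eigenvalue determined by the sign of $a_j(2)$.
\item The weights $\omega_j=\Gamma(k-1)(4\pi)^{1-k}\|F_j\|^{-2}$ satisfy $\sum_j\omega_j\lesssim1$. This follows from the Petersson formula for the first Fourier coefficient, on discarding the oldforms by positivity.
\end{enumerate}

\begin{lemma}\label{sieve}
For any vectors $z_j$ in a Hilbert space,
\begin{equation*}
\sum_j\frac{\|z_j\|^2}{\omega_j}\lesssim\sum_{n\ge1}e^{-n/\ell}\Big\|\sum_ja_j(n)z_j\Big\|^2 .
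\end{equation*}
\end{lemma}

\begin{proof}
It suffices to treat scalars. Put $b(n)=\sum_ja_j(n)z_j$. Let $b_\pm(n)$ and $G_\pm$ be the parts of $b(n)$ and of $\sum_jz_jF_j$ which come from the indices with $\pm a_j(2)>0$. By ii),
\begin{equation*}
b_\pm(n)=\tfrac12\big(b(n)\pm\sqrt2\,b(2n)\big).
\end{equation*}
The function $y^k|G_\pm|^2$ is invariant under the group generated by $\Gamma_0(2)$ and $z\mapsto-1/(2z)$. This group contains $\Gamma_0(2)$ with index two, and each of its orbits meets the set $\{|x|\le1/2,\ |z|^2\ge1/2\}$, where $y\ge1/2$. By Parseval's identity,
\begin{equation*}
\|G_\pm\|^2\le2\int_{1/2}^\infty\int_0^1|G_\pm|^2y^{k-2}\,dx\,dy=\frac{2\,\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{n\ge1}|b_\pm(n)|^2\,\Theta(n),
\end{equation*}
where
\begin{equation*}
\Theta(n)=\frac1{\Gamma(k-1)}\int_{2\pi n}^\infty t^{k-2}e^{-t}\,dt\le\min\big(1,\,2^{k-1}e^{-\pi n}\big)\lesssim e^{-2n/\ell}.
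\end{equation*}
Now use i), and add the inequalities for the two signs.
\end{proof}

\subsection{Proof of Proposition \ref{L4}}

Write quaternions as $\alpha=a+v$ and $\beta=a'+v'$, with $a,a'$ real and $v,v'$ pure. Let $T_n'$ be the part of $T_n$ which comes from non-real $\alpha$. The difference $T_n-T_n'$ vanishes unless $n$ is a square, in which case it equals $\mathrm{Id}/12$. Since $\|\mathrm{Id}\|_*^2\lesssim\ell$,
\begin{equation}\label{real}
\sum_{n\ge1}\frac1n\|T_n-T_n'\|_*^2\lesssim\ell .
\end{equation}
For non-real $\alpha,\beta\in\mathcal O(n)$, Lemma \ref{osc} gives
\begin{equation*}
|\langle\rho(\alpha),\rho(\beta)\rangle_*|\lesssim
\begin{cases}
\ell^{-1}\big(|v\times v'|/n\big)^{-5/4},&v\times v'\ne0,\\[2pt]
n/(|v||v'|),&v\times v'=0 .
\end{cases}
\end{equation*}
We sum over $X\le n<2X$. The vectors $2\alpha,2\beta$ lie in $\Z^4$, so Lemma \ref{count} applies with $H\asymp\sqrt X$. Its first part, used on dyadic ranges of $|v\times v'|/n$, shows that the numbers $(|v\times v'|/n)^{-5/4}$ have sum $O(X^3)$. Its second part handles the pairs with $v\times v'=0$. Therefore
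\begin{equation}\label{block}
\sum_{X\le n<2X}\frac1n\|T_n'\|_*^2\lesssim\frac{X^2}{\ell}+X .
\end{equation}
Apply Lemma \ref{symbol}, and then Lemma \ref{sieve} with $z_j=E_j$. By \eqref{spectral}, \eqref{real} and \eqref{block},
\begin{equation*}
\sum_j\frac1{\omega_j}\int f_j^4\,d\sigma\lesssim\ell\sum_{n\ge1}\frac{e^{-n/\ell}}{n}\|T_n\|_*^2\lesssim\ell^2 .
\end{equation*}
The Cauchy--Schwarz inequality and iii) now give $\sum_j(\int f_j^4\,d\sigma)^{1/2}\lesssim\ell$. Since $\ell\lesssim d_\ell$ whenever $d_\ell\ne0$, the proof is complete. \qed

\appendix

\section{Auxiliary Lemmas}\label{appendix}

We prove here the analytic estimate and the arithmetic estimate used in Section \ref{hecke}.

\subsection{An oscillatory integral}

\begin{lemma}\label{osc}
Let $\alpha=c+se$ and $\beta=c'+s'e'$ be unit quaternions, with $e,e'\in\Sp$ and $s,s'>0$. Put $\vartheta=|e\times e'|$ and $\eta=ss'\vartheta$. Then $|\langle\rho(\alpha),\rho(\beta)\rangle_*|$ is $O(\ell^{-1}\eta^{-5/4})$ if $\eta>0$, and $O(1/(ss'))$ if $\eta=0$.
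\end{lemma}

\begin{proof}
The map $w\mapsto B(w)=\rho(c'+s'w)$ from $\Sp$ to $\mathrm{End}(\Hl)$ commutes with rotations. Hence $\Pi_mB(w)$ is a vector-valued spherical harmonic of degree $m$ in $w$, and
\begin{equation*}
\sum_m\hat k_L(m)\,\Pi_m\rho(\beta)=\int k_L(w,e')B(w)\,d\sigma(w).
\end{equation*}
The character formula gives $\langle\rho(\alpha),B(w)\rangle=U_{2\ell}(cc'+ss'\,e\cdot w)$, where $U_{2\ell}$ is the Chebyshev polynomial of the second kind. Therefore
\begin{equation*}
\langle\rho(\alpha),\rho(\beta)\rangle_*=\sum_{L\le2\ell}\frac{I_L}{L},\qquad I_L=\int_{-1}^1U_{2\ell}(cc'+ss't)\,p_L(t)\,dt,
\end{equation*}
where $p_L$ is the density of $t=e\cdot w$ under $k_L(w,e')\,d\sigma(w)$. Put $N=2\ell+1$ and $C_N(\cos\phi)=\cos N\phi$. Then $U_{2\ell}$ has the first and second primitives
\begin{equation*}
\frac{C_N}{N}=O(\ell^{-1}),\qquad\frac1{2N}\Big(\frac{C_{N+1}}{N+1}-\frac{C_{N-1}}{N-1}\Big)=O(\ell^{-2})\qquad\text{on }[-1,1].
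\end{equation*}
In polar coordinates $(\theta,\varphi)$ about $e$ we have $p_L=\frac1{4\pi}\int k_L\,d\varphi$ and $\partial_t=-(\sin\theta)^{-1}\partial_\theta$.

Suppose first that $\vartheta\ge2/L$. On the support of $k_L(\cdot,e')$, which has area $O(L^{-2})$, we have $\sin\theta\ge\vartheta/2$. Hence $|\partial_t^ik_L|\lesssim L^2(L/\vartheta)^i$ and $\|p_L^{(i)}\|_{L^1}\lesssim(L/\vartheta)^i$ for $i=1,2$, and $p_L$ vanishes near $\pm1$. Integrating by parts once or twice,
\begin{equation*}
|I_L|\lesssim\min_{i=1,2}\Big(\frac{L}{\ell\eta}\Big)^i\le\Big(\frac L{\ell\eta}\Big)^{5/4}.
\end{equation*}
These values of $L$ contribute $O(\ell^{-1}\eta^{-5/4})$ in total.

Suppose next that $\vartheta<2/L$. Then the support lies within distance $O(1/L)$ of $\pm e$. So $p_L\lesssim L^2$ and
\begin{equation*}
\|p_L'\|_{L^1}\lesssim\iint|\partial_\theta k_L|\,d\theta\,d\varphi\lesssim L^2 .
\end{equation*}
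One integration by parts gives $|I_L|\lesssim L^2/(\ell ss')$. These values of $L$ contribute $O(1/(\ell\eta))$ if $\eta>0$, and $O(1/(ss'))$ if $\eta=0$. Since $\eta\le1$, the lemma follows.
\end{proof}

\subsection{Pairs of lattice points of equal norm}

\begin{lemma}\label{count}
For $H\ge1$, consider the pairs $\alpha=(a,v)$, $\beta=(a',v')$ in $\Z\times\Z^3$ with $H/2<|\alpha|=|\beta|\le H$.
\begin{enumerate}[i)]
\item For $0<\tau\le1$, the number of pairs with $0<|v\times v'|\le\tau H^2$ is $O(\tau^{3/2}H^6)$.
\item The sum of $1/(|v||v'|)$ over the pairs with $v\times v'=0$ and $v,v'\ne0$ is $O(H^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Below, $\varepsilon>0$ is arbitrarily small, and constants may depend on it.

\emph{Part i) for $\tau\ge H^{-1/2}$.} Tile $\R^4$ by cubes of side $b=\tau H/100$, so that $b^2\gtrsim H$. Let $N(Q,Q')$ be the number of integer pairs in $Q\times Q'$ with equal norms. By the Cauchy--Schwarz inequality, $N(Q,Q')^2\le N(Q,Q)N(Q',Q')$.

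Let $Q$ be a cube which meets the shell $H/2<|\alpha|\le H$. Its centre $z$ has $|z|\asymp H$. For a pair counted by $N(Q,Q)$, put $p=\alpha-\beta$ and $q=\alpha+\beta$. Then
\begin{equation*}
p\cdot q=0,\qquad|p|\le2b,\qquad|q-2z|\le2b,
\end{equation*}
and consequently $|p\cdot z|\lesssim b^2$. The case $p=0$ gives $O(b^4)$ pairs. Otherwise write $p=gm$, with $g\ge1$ and $m$ primitive. The lattice $m^\perp\cap\Z^4$ has covolume $|m|$, and it contains three independent vectors of length at most $|m|\le2b$. So there are $O(b^3/|m|)$ choices for $q$. For $P\ge1$, the number of integer vectors with $|m|\le P$ and $|m\cdot z|\lesssim b^2$ is $O(P^3b^2/H)$. Summing over dyadic ranges of $|m|\le2b/g$, and then over $g$, we get
\begin{equation*}
N(Q,Q)\lesssim b^4+b^3\sum_{g\ge1}\Big(\frac bg\Big)^2\frac{b^2}{H}\lesssim\frac{b^7}{H}.
\end{equation*}

If $Q\times Q'$ contains one of the pairs to be counted, then it lies in the region
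\begin{equation*}
|\alpha|\asymp|\beta|\asymp H,\qquad\big||\alpha|-|\beta|\big|\lesssim\tau H,\qquad|v\times v'|\lesssim\tau H^2 .
\end{equation*}
This region has volume $O(\tau^3H^8)$. Indeed, for independent uniform points of the unit sphere of $\R^4$, the probability that $|v\times v'|\le C\tau$ is at most a constant times $\tau^2\,\E[|v|^{-2}|v'|^{-2}]$, and this expectation is finite. Hence there are $O(\tau^{-5})$ relevant pairs of cubes, and the total count is $O(\tau^{-5}b^7/H)=O(\tau^2H^6)$.

\emph{Part i) for $\tau<H^{-1/2}$.} We first note that, for $P,R\ge1$,
\begin{equation}\label{orth}
\#\{x,y\in\Z^3\setminus\{0\}:\ |x|\le P,\ |y|\le R,\ x\cdot y=0\}\lesssim(PR)^{2+\varepsilon}.
\end{equation}
Indeed, if $x_iy_i\ne0$ for some $i$, the other four coordinates determine this product, and the divisor bound applies. Otherwise $x$ and $y$ have disjoint supports, which leaves $O(P^2R+PR^2)$ possibilities.

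Put $x=v-v'$, $y=v+v'$ and $Y=2\tau H^2$. Then
\begin{equation*}
0<|x\times y|\le Y,\qquad(a-a')(a+a')=-x\cdot y .
\end{equation*}
Write $x=gm$, with $g\ge1$ and $m$ primitive, and let $P/2<|m|\le P$ with $P\lesssim H$ dyadic. The non-zero vector $m\times y$ is orthogonal to $m$, has length at most $Y/g$, and determines $y$ modulo $\Z m$. By \eqref{orth}, the number of pairs $(x,y)$ is at most a constant times
\begin{equation*}
H^\varepsilon\sum_{g\le Y}\sum_{P}\frac HP\Big(\frac{PY}{g}\Big)^2\lesssim H^{2+\varepsilon}Y^2 .
\end{equation*}
If $x\cdot y\ne0$, there are $O(H^\varepsilon)$ choices for $(a,a')$. If $x\cdot y=0$, there are $O(H)$ choices; but then $|x||y|\le Y$, and \eqref{orth} leaves only $O(H^\varepsilon Y^2)$ pairs $(x,y)$. The total is $O(\tau^2H^{6+2\varepsilon})$. For $\varepsilon=1/8$ this is $O(\tau^{3/2}H^6)$.

\emph{Part ii).} The pairs with $v'=\pm v$ have $a'=\pm a$, and contribute
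\begin{equation*}
O\Big(H\sum_{0<|v|\le H}|v|^{-2}\Big)=O(H^2).
\end{equation*}
For the others, write $v=gm$ and $v'=g'm$, with $m$ primitive and $|g|\ne|g'|$. Then $a^2-a'^2$ is a given non-zero integer, so there are $O(H^\varepsilon)$ choices for $(a,a')$. Summing over $g$, $g'$ and $m$, we find that these pairs contribute $O(H^{1+\varepsilon}\log^2H)$.
\end{proof}

\end{document}
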